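# Minimax Estimation of Long Run Averages in Chaotic Dynamical Systems with Noisy Observations

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine how accurately the long run statistics of an unknown deterministic chaotic system can be learned from $n$ noisy evaluations of its one step map. The map has $s\ge3$ derivatives and a uniformly hyperbolic attractor in dimension $d$, and the target is the average of an observable under the physical measure. When the evaluation points are chosen sequentially, the minimax rate is $n^{-(s-1)/(2s)}$ up to logarithmic factors. This holds in every dimension, for every such attractor, and for every observable that is not cohomologous to a constant. The rate is attained by extrapolating noisy simulations to zero noise, without fitting a model. When the evaluation points are uniformly distributed and $s>d/2$, the rate depends on the fractal geometry of the attractor. At a smooth map and for a generic observable, the local minimax exponent is the solution $\rho$ of $\rho\{2s+d-D_{1/(1-\rho)}\}=s-1$, where $D_q$ is the Rényi dimension of the physical measure. A bias corrected estimator attains this exponent without knowing $D_q$.

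## 1 Introduction

Evolution laws are increasingly learned from data in climate science, fluid mechanics and molecular simulation. A model is fitted to noisy one step transitions and then iterated to predict long run averages. For a chaotic system, individual forecasts lose all accuracy after a short time, so these averages are the main quantities that remain predictable.

Small one step error does not by itself give accurate averages. Errors grow exponentially along trajectories, and a deterministic system has no process noise to regularize its invariant law. That law, called the physical or Sinai–Ruelle–Bowen (SRB) measure, is often supported on a fractal, and it depends on the derivative of the map as well as on its values.

The resulting sample complexity has remained unknown. Zhang, Harlim and Li (2021) bound the error in the invariant statistics of learned ergodic diffusions, and single out the deterministic case as a much harder open problem. Park, Yang and Chandramoorthy (2024) ask for the sample complexity of learning physical behavior. Their guarantee assumes that the fitted Jacobian is accurate and that shadowing orbits are typical. Louw and Ortega (2025) give conditions under which an accurate surrogate reproduces long run statistics. For hyperbolic attractors, the differentiability theorem of Ruelle (1997), combined with the regression rates of Stone (1982), gives the plug in bound $n^{-(s-3)/(2s+d)}$ up to logarithms. Even Lipschitz dependence on the $C^1$ norm would improve this only to $n^{-(s-1)/(2s+d)}$. Finite time trajectories of a noisily observed vector field are treated by Koltchinskii, Sakhanenko and Cai (2007). We know of no earlier minimax rate for the physical measure in this observation model.

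Our arguments draw on several established ideas. Splitting the response of a hyperbolic system into a shadowing term and a Jacobian term goes back to Ruelle (1997) and Dolgopyat (2004). Small noise perturbations are studied by Lin (2005), Gouëzel and Liverani (2006) and Galatolo and Marsan (2021). Extrapolation is used to remove bias by Talay and Tubaro (1990), Cook and Stefanski (1994) and, for noisily observed diffusions, Maillet and Szymanski (2024). Our second estimator combines one step correction (Bickel et al., 1993) with the theory of linear functionals (Donoho and Liu, 1991). The lower bounds use a commutator in the manner of DiPerna and Lions (1989), a flux argument like those for passive scalars (Bedrossian, Blumenthal and Punshon-Smith, 2022), and a rescaling in the manner of Yomdin (1987).

The contribution of this paper is to answer the sample complexity question for uniformly hyperbolic attractors observed through noisy evaluations, with matching exponents under both sequential and random designs. Two ingredients make this possible. The first is an exact finite horizon change of variables, which costs one derivative and only powers of the horizon. The second is a construction showing that this derivative is really lost, at every small scale and on every attractor.

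## 2 Background and Notations

This section specifies the dynamics, the observation model and the risk.

The state space is the torus $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, and maps are identified with their lifts to $\mathbb R^d$. Attractors in bounded regions of $\mathbb R^d$ are covered by rescaling. We write $C^s$ for the functions whose derivatives of order $\lceil s\rceil-1$ are Hölder with exponent $s+1-\lceil s\rceil$. In particular, $\|\cdot\|_{C^1}$ is the Lipschitz norm. For a set $E$, we write $|E|$ for its volume and $E^h$ for its $h$-neighborhood.

**Assumption 1.** The map $T_0:\mathbb T^d\to\mathbb T^d$ is $C^s$ with $s\ge3$. There is an open set $U$ such that $T_0(\bar U)\subset U$ and $T_0$ maps a neighborhood of $\bar U$ diffeomorphically onto its image. The attractor $\bigcap_{k\ge0}T_0^k(U)$ is hyperbolic, topologically mixing and not a single point.

For any $L>0$, the unknown map belongs to
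$$\mathcal T=\{T:\ \|T-T_0\|_{C^s}\le L,\ \|T-T_0\|_\infty\le\eta\}.$$
The neighborhood $U$ and the constant $\eta$ are taken small, as specified in Sections S.1 and S.2. We call $T$ *interior* if both inequalities are strict.

Each $T\in\mathcal T$ has a mixing hyperbolic attractor $\Lambda_T\subset U$ with SRB measure $\mu_T$. For a known observable $\varphi$ with $\|\varphi\|_{C^s}\le1$, the estimand is
$$\tau(T)=\int\varphi\,d\mu_T=\lim_{p\to\infty}\frac1p\sum_{k<p}\varphi(T^kx)\quad\text{for Lebesgue almost every }x\in U.$$

We observe pairs $(x_i,Z_i)$, $i=1,\dots,n$, where
$$Z_i=T(x_i)+\sigma\xi_i,$$
the $\xi_i$ are independent $N(0,I_d)$ vectors, and $\sigma>0$ is fixed. In a *sequential design*, $x_i$ is chosen from the earlier data and independent randomization. In the *random design*, the $x_i$ are independent and uniform on $[0,1]^d$.

To describe the difficulty at a particular map, let
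$$\mathcal T_n(T)=\{T'\in\mathcal T:\|T'-T\|_\infty\le n^{-1/(2s)}\},\qquad
R_n(T,\varphi)=\inf\sup_{T'\in\mathcal T_n(T)}\mathbb E_{T'}|\widehat\tau-\tau(T')|.$$
We write $R_n^{\rm seq}$ when the infimum is over all sequential designs and estimators. We write $R_n^{\rm rnd}$ when it is over all estimators under the random design.

## 3 Methodology

We give one estimator for each design. Both use a fixed $C^\infty$ probability density $\psi$ with compact support in $U$.

### 3.1 Extrapolation under sequential design

Feeding each observation back as the next input simulates the system with additive noise. Averaging repeated evaluations reduces this noise, at a proportional cost. Algorithm 1 runs several noise levels and extrapolates to zero.

**Algorithm 1. Zero noise extrapolation**

1. *(Tuning)* Set $S=\lceil s\rceil$, $m=\lceil(\log n)^{5/4}\rceil$, $M=\lceil m^2(n/m^3)^{1/s}\rceil$ and $n_0=\lfloor n/(S^2mM)\rfloor$.
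2. *(Simulation)* For each $i=1,\dots,S$, run $n_0$ independent trajectories of length $m$ started from $\psi$. Each new state is the mean of $iM$ noisy evaluations at the current state. Let $\bar\varphi_i$ be the mean of $\varphi$ over the final states.
3. *(Extrapolation)* Return $\widehat\tau=\sum_{i=1}^S w_i\bar\varphi_i$, where $w_i=\prod_{1\le j\le S,\,j\ne i}i/(i-j)$.

The algorithm uses at most $n$ evaluations. It needs $s$ and $\psi$, but not $T_0$, $\sigma$ or any hyperbolicity constant.

### 3.2 Bias correction under random design

Under the random design we fit a pilot map and correct its long run average to first order. The sensitivity at horizon $m$ to a vector field $X$ is
$$\ell_T(X)=\frac{d}{dt}\Big|_{t=0}\int\varphi\{(T+tX)^m x\}\,\psi(x)\,dx. \tag{1}$$
Let $(e_\lambda)$ be an orthonormal basis of $L^2(\mathbb T^d;\mathbb R^d)$ made of periodized, compactly supported wavelets of class $C^{\lceil s\rceil+1}$. Each has a dyadic scale $h$, and the constant functions have scale one.

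**Algorithm 2. Trimmed one step estimator**

1. *(Pilot)* From half of the sample, compute the linear wavelet estimator of $T-T_0$ at resolution $(\log n/n)^{1/(2s+d)}$. Add $T_0$, and let $\widehat T$ be a nearest element of $\mathcal T$ in the supremum norm.
2. *(Sensitivities)* With $m=\lceil\log^2n\rceil$, compute $a_\lambda=\ell_{\widehat T}(e_\lambda)$ at all scales $h\ge n^{-1/(2s)}$.
3. *(Trimming)* At each scale, discard the $\lfloor1/(nh^{2s+d})\rfloor$ indices with the largest $|a_\lambda|$, or all indices if there are fewer.
4. *(Correction)* Let $\widehat c_\lambda$ be the mean of $\{Z_i-\widehat T(x_i)\}\cdot e_\lambda(x_i)$ over the other half. Return $\tau(\widehat T)+\sum_{\rm retained}a_\lambda\widehat c_\lambda$, truncated to $[-1,1]$.

The largest sensitivities are discarded because correcting them could add more variance than it removes bias.

## 4 Theory

Section 4.1 gives the rate under sequential design, Section 4.2 the rate under random design, and Section 4.3 two examples. All proofs are in the Supplementary Material.

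### 4.1 Sequential design

**Theorem 4.1.** *Suppose that Assumption 1 holds.*

*(a) For all large $n$, Algorithm 1 satisfies*
$$\sup_{T\in\mathcal T}\mathbb E_T|\widehat\tau-\tau(T)|\le C\Big(\frac{\log^4n}{n}\Big)^{(s-1)/(2s)}.$$

*(b) Let $T$ be interior, and let $\varphi$ have different averages on two periodic orbits in $\Lambda_T$. Then there is $c>0$ such that, for all large $n$,*
$$R_n^{\rm seq}(T,\varphi)\ge c\,n^{-(s-1)/(2s)}(\log n)^{-6s-12}.$$

The condition in (b) says that $\varphi$ is not cohomologous to a constant. It holds on an open dense set of observables. The exponent depends on neither the dimension nor the Lyapunov exponents, and it is below $1/2$ for every finite $s$. It equals the exponent for locating a minimum from noisy function values (Polyak and Tsybakov, 1990), another problem in which the target depends on a derivative of what is observed.

### 4.2 Random design

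For dyadic $h$ and $q>1$, define
$$\mathcal Z_q(h)=\sum_Q\mu_T(Q)^q,\qquad D_q=\liminf_{h\to0}\frac{\log\mathcal Z_q(h)}{(q-1)\log h}, \tag{2}$$
where $Q$ ranges over the dyadic cubes of side $h$. This is the lower Rényi dimension of $\mu_T$ (Hentschel and Procaccia, 1983). It lies in $[0,d]$ and is nonincreasing in $q$. It is also continuous, because $(q-1)D_q$ is concave.

Consequently $a\mapsto a\{2s+d-D_{1/(1-a)}\}$ is continuous and strictly increasing on $(0,1)$. There is therefore a unique $\rho=\rho(T)$ with
$$\rho\,\{2s+d-D_{1/(1-\rho)}\}=s-1, \tag{3}$$
and $\rho\le(s-1)/(2s)$.

**Theorem 4.2.** *Suppose that Assumption 1 holds and $s>d/2$.*

*(a) For every $T\in\mathcal T$ and $\varepsilon>0$, Algorithm 2 satisfies*
$$\sup_{T'\in\mathcal T_n(T)}\mathbb E_{T'}|\widehat\tau-\tau(T')|\le C_{T,\varepsilon}\,n^{-\rho(T)+\varepsilon}.$$

*(b) Let $T$ be interior and $C^\infty$. For all $\varphi$ in a residual subset of the unit ball of $C^s$, and all $\varepsilon>0$,*
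$$\limsup_{n\to\infty}n^{\rho(T)+\varepsilon}R_n^{\rm rnd}(T,\varphi)=\infty.$$

*(c) If, in addition, the lower limit in (2) is a limit for every $q>1$, then*
$$\sup_{\|\varphi\|_{C^s}\le1}R_n^{\rm rnd}(T,\varphi)=n^{-\rho(T)+o(1)}.$$

Under random sampling, the ambient dimension in the plug in exponent is thus replaced by the codimension $d-D_q$. Thin attractors are harder, because few design points fall near them. The relevant order $q$ lies between $1$ and $2$, the orders of the information dimension and the correlation dimension. Sequential design gives a polynomial improvement whenever $D_q<d$.

### 4.3 Examples

For a volume preserving Anosov map, $D_q=d$, and the two designs have the same exponent.

For the solenoid $(t,z)\mapsto(2t,\ z/4+e^{2\pi it}/2)$ we have $d=3$. Balls of radius $h$ centered on the attractor have mass of order $h^{3/2}$, so $D_q=3/2$. With $s=4$, the exponent is $3/8$ under sequential design and $6/19$ under random design. A plug in bound through the $C^1$ norm would give $3/11$.

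## 5 Discussion

Estimating a long run average of a hyperbolic system costs one derivative of the map. The dimension affects the exponent only when the experimenter cannot choose where to sample.

Three extensions are natural. The first is to close the logarithmic gap in Theorem 4.1 and to adapt to unknown $s$. The second is to treat flows, whose neutral direction requires a separate analysis of mixing. The third is to treat nonuniformly hyperbolic systems.

The results have several limitations. They assume uniform hyperbolicity and exactly known inputs, and their constants depend on the dimension. The lower bound under random design is proved at $C^\infty$ maps, for generic or worst case observables. Finally, the results concern averages inferred from one step evaluations. If a long undisturbed orbit of the target system can be observed, its time average already converges at rate $n^{-1/2}$.

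## Supplementary Material

Section S.1 lists the published results that we use. Sections S.2 to S.5 prove the upper bounds, and Sections S.6 to S.8 prove the lower bounds.

### S.1 Standard results and conventions

We use the interpolation inequality $\|X\|_{C^i}\le C\|X\|_\infty^{1-i/s}\|X\|_{C^s}^{i/s}$ for $0<i<s$. It shows that $\mathcal T$ lies in any prescribed $C^{5/2}$ neighborhood of $T_0$ once $\eta$ is small.

**(F1) Exponential convergence.** If $U$ and $\eta$ are small, there are $C$ and $\theta<1$ such that
$$\Big|\int(g\circ T^k)\,p\,dx-\int g\,d\mu_T\int p\,dx\Big|\le C\theta^k\|g\|_{C^1}\|p\|_{C^1}$$
for all $T\in\mathcal T$, all $k\ge0$, and all Lipschitz $g$ and $p$ with $p$ supported in $U$.

This is the spectral gap for a mixing hyperbolic attractor (Viana, 1997, Chapter 4; Baladi and Tsujii, 2007; Gouëzel and Liverani, 2008). Uniformity in $T$ is the stability of that gap (Keller and Liverani, 1999; Gouëzel and Liverani, 2006, Section 2; Baladi, 2018, Chapter 5).

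**(F2) Hyperbolic geometry.** The projection $\Pi^u$ onto the unstable bundle along the stable bundle is Hölder on $\Lambda_T$, with some exponent $\alpha\in(0,1)$. Orbits in $U$ approach $\Lambda_T$ at a uniform exponential rate. Local unstable manifolds have uniform size and are uniformly expanded (Bowen, 1975; Katok and Hasselblatt, 1995).

**(F3) Central limit theorem.** Under the condition of Theorem 4.1(b), the law of $p^{-1/2}\sum_{k<p}\{\varphi\circ T^k-\tau(T)\}$ under $\mu_T$ converges to a nondegenerate normal law (Bowen, 1975; Parry and Pollicott, 1990, Chapter 4).

**(F4) Two point bound.** If the data laws under $T$ and $T+X$ have Kullback–Leibler divergence $\mathrm{KL}$, then every estimator has risk at least $\frac14e^{-\mathrm{KL}}|\tau(T+X)-\tau(T)|$ at one of the two maps (Tsybakov, 2009, Chapter 2). By the chain rule, $\mathrm{KL}\le n\|X\|_\infty^2/(2\sigma^2)$ for every sequential design. Under the random design, $\mathrm{KL}=n\|X\|_{L^2}^2/(2\sigma^2)$.

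Fix an open set $V$ with $\operatorname{supp}\psi\subset V$ and $\bar V\subset U$. Write $y_k=T^ky$ and $\mu=\mu_T$. Dominating $1_V$ by a smooth function in (F1) gives, for Lipschitz $g\ge0$, Borel $E$ and $h\le1$,
$$\int_Vg(y_k)\,dy\le C\!\int g\,d\mu+C\theta^k\|g\|_{C^1},\qquad
|\{y\in V:y_k\in E\}|\le C\mu(E^h)+C\theta^k/h. \tag{S.1}$$

Constants never depend on the horizon $m$. In Sections S.2 to S.4 they are also uniform over $\mathcal T$.

Put $j_0=\lceil m^{3/4}\rceil$. When $m=\lceil\log^2n\rceil$, the quantity $e^{-cj_0}$ is smaller than every power of $1/n$. When $m=\lceil\log^2h\rceil$, it is smaller than every power of $h$. We call such terms *negligible*.

### S.2 A change of variables along shadowing orbits

Choose a smooth field of projections $\Pi$ near $\bar U$ that is close on $\Lambda_{T_0}$ to the unstable projection of $T_0$. For $y\in V$ and $v=(v_0,\dots,v_{2m})$, set
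$$Bv=\Big(\{I-\Pi(y_0)\}v_0,\ \ \{v_{k+1}-DT(y_k)v_k\}_{0\le k<2m},\ \ \Pi(y_{2m})v_{2m}\Big).$$
The first and last entries are regarded as elements of $\ker\Pi(y_0)$ and $\operatorname{range}\Pi(y_{2m})$, so $B$ is square. We call the middle entries rows $0,\dots,2m-1$.

Sequences carry the maximum norm and matrices the induced norm. Then
$$\|B^{-1}\|\le C,\qquad|\operatorname{tr}A|\le d(2m+1)\|A\|\ \text{ for every matrix $A$ of this size}. \tag{S.2}$$

To verify the first bound, use an adapted metric and write $DT$ in blocks with respect to $\Pi$. For suitable $\Pi$ and small $U$ and $\eta$, the stable block and the inverse of the unstable block are uniform contractions, and the off diagonal blocks are as small as we wish. Without the off diagonal blocks, solve the stable component forward and the unstable component backward, summing geometric series. A Neumann series then restores the off diagonal blocks.

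**Lemma S.1.** *Let $X_0,\dots,X_{2m-1}\in C^s$ satisfy $\delta=\max_k\|X_k\|_{C^1}\le c$. Put $f_k=T+X_k$ and $f^k=f_{k-1}\circ\dots\circ f_0$. For each $y\in V$ there is a unique $v$ in a fixed small ball such that $x_k=y_k+v_k$ satisfies*
$$x_{k+1}=f_k(x_k),\qquad\{I-\Pi(y_0)\}v_0=0,\qquad\Pi(y_{2m})v_{2m}=0.$$
*Moreover $\|v\|\le C\max_k|X_k(y_k)|$, and for bounded measurable $g$,*
$$\int g(f^mx)\psi(x)\,dx=\int_Vg(y_m+v_m)\,\psi(y+v_0)\,J\,dy, \tag{S.3}$$
$$\log J=\operatorname{tr}\log(B^{-1}B_1)-\operatorname{tr}\log(B^{-1}B_2).$$
*Here $B_2$ is $B$ with $DT(y_k)$ replaced by $Df_k(x_k)$, and $B_1-B$ is a uniformly bounded linear function of $(v_0,v_{2m})$. In particular $|\log J|\le Cm\delta$.*

*Proof. Step 1 (existence).* The equations say that $Bv=(0,\mathcal N(v),0)$, where
$$\mathcal N(v)_k=T(y_k+v_k)-T(y_k)-DT(y_k)v_k+X_k(y_k+v_k).$$
On a ball of radius $c_1$, the map $\mathcal N$ has Lipschitz constant at most $Cc_1+\delta$. By (S.2), the contraction principle gives $v$ and its bound. By the implicit function theorem, $H(y)=y+v_0(y)$ is continuously differentiable.

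*Step 2 (injectivity and range).* Suppose $H(y)=H(y')$, with lifts chosen so that equality holds in $\mathbb R^d$. Then $w_k=y_k'-y_k=v_k-v_k'$ is $O(\delta)$. The middle entries of $Bw$ are $O(\|w\|^2)$. Its first entry is $\{\Pi(y_0)-\Pi(y_0')\}v_0'=O(\delta\|w\|)$, and its last entry is bounded in the same way. Thus $\|w\|\le C\delta\|w\|$, so $w=0$.

For $x\in\operatorname{supp}\psi$, the map $y\mapsto x-v_0(y)$ sends the closed ball of radius $C\delta$ about $x$ into itself. Brouwer's theorem gives $x\in H(V)$.

*Step 3 (Jacobian).* Near a given $y$, write the boundary conditions as $P_0(y_0)v_0=0$ and $P_1(y_{2m})v_{2m}=0$. Here $P_0$ and $P_1$ are $I-\Pi$ and $\Pi$, followed by the orthogonal projections onto their ranges at the given orbit. Differentiating in $y$ yields
$$\begin{pmatrix}P_0\\P_1\,Df^{2m}(x_0)\end{pmatrix}DH=\begin{pmatrix}\widetilde P_0\\\widetilde P_1\,DT^{2m}(y)\end{pmatrix},$$
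where $\widetilde P_0e=P_0e-(\partial_eP_0)v_0$ and $\widetilde P_1e=P_1e-(\partial_eP_1)v_{2m}$.

Let $B_1$ be $B$ with boundary entries $\widetilde P_0$ and $\widetilde P_1$. Eliminating the unknowns with indices $1,\dots,2m$ shows that the two stacked matrices have determinants $\det B_2$ and $\det B_1$, up to a common sign. Hence $\det DH=\det B_1/\det B_2$. Since $\|B_i-B\|\le C\delta$, this ratio equals $J>0$. The substitution $x=H(y)$ gives (S.3). ∎

### S.3 Proof of Theorem 4.1(a)

For $\omega\in(\mathbb R^d)^m$, let $F(\omega)=\int\varphi(x_m)\psi(x_0)\,dx_0$, where $x_{k+1}=T(x_k)+\omega_k$.

**Lemma S.2.** *There is a polynomial $\mathcal P$ of degree less than $s-1$, with $\mathcal P(0)=F(0)$, such that $|F(\omega)-\mathcal P(\omega)|\le C(m\|\omega\|)^{s-1}$ for all $\omega$.*

*Proof.* Apply Lemma S.1 with $X_k=\omega_k$ for $k<m$ and $X_k=0$ otherwise. The map $\mathcal N$ acts coordinatewise, so its $C^s$ norm with respect to the maximum norms is bounded independently of $m$. By (S.2) and the implicit function theorem, the same holds for $\omega\mapsto v$ on a fixed ball.

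It follows that $B_1$ and $B_2$ are bounded in $C^{s-1}$ as functions of $\omega$. By the trace bound in (S.2), so is $m^{-1}\log J$, which vanishes at $\omega=0$. As a function of $m\omega$, the integrand in (S.3) is therefore bounded in $C^{s-1}$ on $\|m\omega\|\le c$.

Taylor's formula proves the claim on that ball and gives $|\mathcal P(\omega)|\le C(1+m\|\omega\|)^{s-1}$ everywhere. Outside the ball, the claim follows from this bound and $|F|\le1$. ∎

At level $i$ of Algorithm 1, the vector $\omega$ has independent $N\{0,\sigma^2/(iM)\}$ coordinates. Thus $\mathbb E\mathcal P(\omega)$ is a polynomial in $1/i$ of degree less than $S$, with constant term $F(0)$. The $w_i$ are the Lagrange weights that extract this constant term.

Since $\mathbb E\|\omega\|^{s-1}\le C(\log m/M)^{(s-1)/2}$, Lemma S.2 and (F1) give
$$\mathbb E|\widehat\tau-\tau(T)|\le C\theta^m+C\Big(\frac{m^2\log m}{M}\Big)^{(s-1)/2}+\frac C{\sqrt{n_0}}
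\le C(\log m)^{(s-1)/2}\Big(\frac{m^3}n\Big)^{(s-1)/(2s)}.$$
As $m^3=O\{(\log n)^{15/4}\}$, the result follows. ∎

### S.4 First order expansion of the long run average

By the chain rule, $\ell_T=\sum_{j=1}^m\ell_j$, where
$$\ell_j(X)=\int\nabla(\varphi\circ T^{m-j})(y_j)\cdot X(y_{j-1})\,\psi(y)\,dy$$
is the derivative for a perturbation made only in the step from $j-1$ to $j$.

**Lemma S.3.** *Let $T\in\mathcal T$ and $X\in C^s$.*

*(a) If $T+X\in\mathcal T$ and $m\|X\|_{C^1}\le c$, then*
$$|\tau(T+X)-\tau(T)-\ell_T(X)|\le Cm^2\|X\|_\infty\|X\|_{C^2}+C\theta^m.$$

*(b) We have $\sum_{j\le j_0}|\ell_j(X)|\le C\theta^{j_0}\|X\|_{C^2}$ and*
$$|\ell_T(X)|\le Cm^2\Big\{\int(|X|+|DX|)\,d\mu_T+\theta^{j_0}\|X\|_{C^2}\Big\}.$$

*Proof.* (a) Put $\Delta=\|X\|_\infty\|X\|_{C^2}$, so that $\|X\|_{C^1}^2\le C\Delta$. In Lemma S.1 take $X_k=X$ for $k<m$ and $X_k=0$ otherwise. Let $w=B^{-1}(0,\{X_k(y_k)\}_k,0)$. Then $v=w+O(\Delta)$. Because $D^2T$ is Lipschitz,
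$$Df_k(x_k)-DT(y_k)=D^2T(y_k)w_k+DX_k(y_k)+O(\Delta).$$
By (S.2), $\log J$ is a term linear in $X$ plus $O(m\Delta)$, and the linear term is $O(m\|X\|_{C^1})$. Hence the integrand in (S.3) is affine in $X$ up to $O(m^2\Delta)$. Replacing $X$ by $tX$ identifies the integral of the linear part with $\ell_T(X)$. Applying (F1) to both maps proves (a).

(b) Apply the same expansion to the perturbation $tX$ in a single step. Together with (S.1), it gives
$$|\ell_j(X)|\le Cm\int_V(|X|+|DX|)(y_{j-1})\,dy\le Cm\Big\{\int(|X|+|DX|)\,d\mu+\theta^{j}\|X\|_{C^2}\Big\}.$$
We use this for $j>j_0$. For $j\le j_0$, integrate by parts:
$$\ell_j(X)=-\int(\varphi\circ T^m)\operatorname{div}\{\psi\,(DT^j)^{-1}(X\circ T^{j-1})\}\,dy.$$
The divergence has integral zero and Lipschitz norm at most $C^j\|X\|_{C^2}$. By (F1), $|\ell_j(X)|\le C^j\theta^m\|X\|_{C^2}$. Since $j_0=o(m)$, summing over $j$ proves (b). ∎

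### S.5 Proof of Theorem 4.2(a)

*Step 1 (pilot).* Let the true map be $T'\in\mathcal T_n(T)$, and put $X=T'-\widehat T$. By the standard supremum norm bound for wavelet estimators (Giné and Nickl, 2016, Chapter 5),
$$\|X\|_\infty\le C(\log n/n)^{s/(2s+d)}$$
with probability at least $1-1/n$. Projection onto $\mathcal T$ at most doubles the error. The exceptional event contributes $O(1/n)$ to the risk, so we condition on a first half sample for which the bound holds.

By interpolation and Lemma S.3(a),
$$\tau(T')-\tau(\widehat T)=\ell_{\widehat T}(X)+O\{m^2(\log n/n)^{2(s-1)/(2s+d)}\}.$$
The remainder is $o(n^{-\rho})$ because $s>d/2$.

The wavelet coefficients of $X$ at scale $h$ satisfy $|c_\lambda|\le Ch^{s+d/2}$. The part of $X$ at scales below $n^{-1/(2s)}$ therefore has $C^1$ norm $O(n^{-(s-1)/(2s)})$ and bounded $C^2$ norm. By Lemma S.3(b), it contributes $O(m^2n^{-\rho})$ to $\ell_{\widehat T}(X)$.

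*Step 2 (size of the sensitivities).* Let $h\ge n^{-1/(2s)}$. For large $n$ we have $\|\widehat T-T\|_\infty\le2n^{-1/(2s)}\le 2h$ and, by interpolation, $m\|\widehat T-T\|_{C^1}\le c$.

Apply (F1) for $\widehat T$ to a cutoff that equals one on a set $E$ and vanishes outside $E^h$. Then use (S.3) with the perturbation $\widehat T-T$, followed by (S.1). This gives
$$\mu_{\widehat T}(E)\le C\mu_T(E^{Ch})+C\theta^m/h.$$
Put $q=1/(1-\rho)\in(1,2)$. The wavelets at scale $h$ have $C^1$ norm $O(h^{-1-d/2})$, and their supports have diameter $O(h)$ and bounded overlap. Lemma S.3(b) now yields
$$A_h:=\Big(\sum_{\lambda\text{ at scale }h}|a_\lambda|^q\Big)^{1/q}\le Cm^2h^{-1-d/2}\mathcal Z_q(h)^{1/q}.$$
Negligible terms have been absorbed, using $\mathcal Z_q(h)\ge h^{d(q-1)}$.

*Step 3 (bias and variance).* Let $\nu=1/(nh^{2s+d})$. By Hölder's inequality, the discarded terms at scale $h$ contribute a bias of at most $Ch^{s+d/2}\nu^{\rho}A_h$.

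Every retained term has $|a_\lambda|\le A_h\nu^{-1/q}$, so the retained terms satisfy $\sum a_\lambda^2\le A_h^2\nu^{1-2/q}$. The $\widehat c_\lambda$ are conditionally unbiased. By orthonormality, the standard deviation of the correction at scale $h$ is at most
$$Cn^{-1/2}A_h\nu^{1/2-1/q}=Ch^{s+d/2}\nu^{\rho}A_h.$$
By (2), $\mathcal Z_q(h)^{1/q}\le C_{T,\varepsilon}h^{\rho D_q-\varepsilon}$. Both errors are therefore at most
$$C_{T,\varepsilon}\,m^2n^{-\rho}h^{s-1-\rho(2s+d-D_q)-\varepsilon}=C_{T,\varepsilon}\,m^2n^{-\rho}h^{-\varepsilon},$$
by (3). Summing over the $O(\log n)$ scales completes the proof. ∎

### S.6 Construction of the alternatives

From now on, $T$ is a fixed interior map and constants may depend on it. Let $h\to0$, and put
$$m=\lceil\log^2h\rceil,\qquad N=m-j_0,\qquad b=h/R,\quad 1\le R\le1/h.$$
Let $K_b$ be the rescaling to radius $b$ of a smooth, even probability density supported in the unit ball. Define
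$$u=\sum_{k<N}\varphi\circ T^k,\qquad\bar u=K_b*u.$$
Write $\mathcal M_rg(x)$ for the average of $g$ over the ball of radius $r$ about $x$.

We show that oscillation of $\bar u$ near the attractor yields a perturbation with a large effect on $\tau$. The oscillation may occur slightly off the support of $\mu$, and the next lemma moves it back.

Extend $\Pi^u$ to an $\alpha$-Hölder matrix field on $\mathbb T^d$, and let $\widetilde\Pi=K_h*\Pi^u$. Then $\|D^i\widetilde\Pi\|_\infty\le C_ih^{\alpha-i}$ for $i\ge1$. Set
$$I_j(z,Y)=\int\nabla(\varphi\circ T^{m-j})(y_j+z)\cdot Y(y_j)\,\psi(y)\,dy,\qquad Y_z(x)=Y\{x-\widetilde\Pi(x)z\}.$$
Note that $I_j(0,Y)=\ell_j(Y\circ T)$.

**Lemma S.4.** *Let $Y$ be a smooth vector field supported in $E^h$, with $\|D^iY\|_\infty\le C_ib^{-i}$ for all $i\ge0$. If $|z|=O(h)$, then $Y_z$ is supported in $E^{Ch}$ and satisfies derivative bounds of the same form. For $j_0<j\le m$,*
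$$|I_j(z,Y)-I_j(0,Y_z)|\le CmR^2h^{\alpha-1}\mu(E^{Ch})+\text{negligible}.$$

*Proof.* The assertions about $Y_z$ follow from the chain rule.

*Step 1 (a block of $B^{-1}$).* For $e\in\mathbb R^d$, let $w$ be the sequence for which $Bw$ equals $e$ in row $j-1$ and zero elsewhere. Define $G_j$ by $w_{j-1}=G_je$, and put $\Pi_j=-DT(y_{j-1})G_j$. Then $w_j=(I-\Pi_j)e$. We claim that
$$|\Pi_j-\widetilde\Pi(y_j)|\le Ch^\alpha. \tag{S.4}$$

Let $y'\in\Lambda_T$ be nearest to $y_j$. Define
$$w_k'=DT^{k-j}(y')\{I-\Pi^u(y')\}e\quad(k\ge j),\qquad w_k'=-DT^{k-j}(y')\Pi^u(y')e\quad(k<j).$$
This sequence solves the same recursion along the orbit of $y'$, and it decays exponentially in $|k-j|$.

By (F2), for small $c$, the two orbits stay within $Ce^{-cj_0}$ of each other when $|k-j|\le cj_0$. Set $w'$ to zero outside this window. Then $B(w-w')$ is negligible, and by (S.2) so is $w-w'$. Hence $\Pi_j-\Pi^u(y')$ is negligible, which proves (S.4).

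*Step 2 (differentiation).* Apply Lemma S.1 with $X_{j-1}=z+tY\circ T$ and all other $X_k=0$. The derivative of the left side of (S.3) at $t=0$ is $I_j(z,Y)$.

At $t=0$ we have $\|v\|=O(h)$, $\|B_2-B\|=O(h)$ and $J=1+O(mh)$. Also
$$x^*:=T(y_{j-1}+v_{j-1})=y_j-\Pi_jz+O(h^2).$$
Differentiating the orbit equations gives $\|\partial_tv\|\le C|Y(x^*)|$. The matrices $\partial_tB_1$ and $\partial_tB_2$ are therefore $O(|Y(x^*)|)$, apart from one additional block of $\partial_tB_2$. That block is $-DY(x^*)DT(x_{j-1})$, in row $j-1$ and the column of $v_{j-1}$. Hence
$$\partial_t\log J=\operatorname{tr}(B_1^{-1}\partial_tB_1)-\operatorname{tr}(B_2^{-1}\partial_tB_2)
=-\operatorname{tr}\{\Pi_jDY(x^*)\}+O\{m|Y(x^*)|+h|DY(x^*)|\}.$$

By (S.4) and the chain rule,
$$DY(x^*)=DY_z(y_j)+O(h^{1+\alpha}b^{-2}+h^\alpha b^{-1})=DY_z(y_j)+O(R^2h^{\alpha-1}).$$
All the derivative terms vanish unless $y_j\in E^{Ch}$. Consequently
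$$I_j(z,Y)=-\int\varphi(y_m)\operatorname{tr}\{\Pi_jDY_z(y_j)\}\,\psi\,dy+O\big(mR^2h^{\alpha-1}|\{y\in V:y_j\in E^{Ch}\}|\big).$$
The same calculation for $I_j(0,Y_z)$ gives the same main term. Subtracting and applying (S.1) proves the lemma. ∎

**Proposition S.5.** *Let $R$, $\gamma\in(0,1]$, a Borel set $E$ and an observable with $\|\varphi\|_{C^s}\le1$ depend on $h$. Suppose that:*

*(i) $R^3\gamma^{-2}\le h^{-\alpha/2}$;*

*(ii) $\mu(E)\ge h^{d+1}$, and $\mu(E^{Ah})=O\{m\mu(E)\}$ for each fixed $A$;*

*(iii) $\int_E\mathcal M_{A_0h}|\nabla\bar u|\,d\mu\ge\gamma\mu(E)/h$ for some fixed $A_0$.*

*Then for small $h$ there is $X$ such that $T+X\in\mathcal T$, $\|X\|_\infty\le h^s$, $\|X\|_{L^2}^2\le Ch^{2s}|E^{Ch}|$, and*
$$\tau(T+X)-\tau(T)\ge c\,\frac{\gamma^2}{mR^{s+1}}\,h^{s-1}\mu(E)-Cm^2h^{2s-2}. \tag{S.5}$$

*Proof.* By (iii), there is $z_0$ with $|z_0|\le A_0h$ such that $W=\nabla\bar u(\cdot+z_0)$ satisfies $\int_E|W|\,d\mu\ge\gamma\mu(E)/h$.

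Take a smooth cutoff $\chi\ge0$ that equals one on $E$, is supported in $E^h$, and has $\|D^i\chi\|_\infty\le C_ih^{-i}$. Since $|u|\le m$, the field $Y=(b/m)\chi W$ satisfies the hypotheses of Lemma S.4. By the Cauchy–Schwarz inequality,
$$\int W\cdot Y\,d\mu\ge\frac{\gamma^2\mu(E)}{mRh}. \tag{S.6}$$

The left side of (S.6) is the sum over $j_0<j\le m$ of the $\mu$-integrals of
$$x\mapsto\nabla\{K_b*(\varphi\circ T^{m-j})\}(x+z_0)\cdot Y(x).$$
Each of these functions has Lipschitz norm $O(b^{-2})$. By (F1), its integral equals $\int K_b(z)I_j(z_0+z,Y)\,dz$ up to a negligible term.

Put $\widetilde Y=\int K_b(z)Y_{z_0+z}\,dz$. Lemma S.4, the first bound in Lemma S.3(b), and (ii) give
$$\ell_T(\widetilde Y\circ T)\ge\frac{\gamma^2\mu(E)}{mRh}-Cm^3R^2h^{\alpha-1}\mu(E)\ge\frac{\gamma^2\mu(E)}{2mRh},$$
where the last step uses (i).

Let $\zeta$ be a fixed smooth cutoff that equals one on $\bar U$ and is supported where $T$ is a diffeomorphism. Set $X=c_0b^s\zeta\,(\widetilde Y\circ T)$. The cutoff does not change $\ell_T$, and $|\operatorname{supp}X|\le C|E^{Ch}|$. Moreover $\|X\|_\infty\le Cc_0b^s$ and $\|X\|_{C^i}\le Cc_0b^{s-i}$ for $0<i\le s$.

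For a small constant $c_0$ we thus have $T+X\in\mathcal T$ and the stated norm bounds. Lemma S.3(a) gives (S.5). ∎

### S.7 Proof of Theorem 4.1(b)

We verify condition (iii) with $E=\mathbb T^d$, $R=m^3$ and $\gamma=c/m$. Subtracting a constant from $\varphi$ does not change $\nabla\bar u$. In Steps 1 and 2 we therefore assume that $\int\varphi\,d\mu=0$ and $|u|\le2m$.

*Step 1 (the commutator is not small).* Put $g=K_h*u$ and $r=g\circ T-K_h*(u\circ T)$. We have $u-u\circ T=\varphi-\varphi\circ T^N$, and $K_h*(\varphi\circ T^N)$ is negligible on $\Lambda_T$ by (F1). Hence
$$\varphi=g-g\circ T+r+O(h)\quad\text{on }\Lambda_T.$$
Sum this identity along $p$ steps and take $L^1(\mu)$ norms. By (F3) and the invariance of $\mu$, for large $p$,
$$c\sqrt p\le4m+p\|r\|_{L^1(\mu)}+Cph.$$
Taking $p$ to be a large constant multiple of $m^2$ gives $\|r\|_{L^1(\mu)}\ge c/m$.

*Step 2 (from the commutator to the gradient).* For $x\in\Lambda_T$ we have $r(x)=\int u(y)k_x(y)\,dy$, where
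$$k_x(y)=K_h(y-Tx)-K_h(T^{-1}y-x)\,|\det DT^{-1}(y)|$$
and $T^{-1}$ is the inverse of $T|_U$. This kernel has integral zero and is supported within $A_0h$ of $Tx$, for a fixed $A_0$. It satisfies $|k_x|\le Ch^{-d}$ and $|\nabla k_x|\le Ch^{-d-1}$.

Replacing $u$ by $\bar u$ changes $r(x)$ by at most $2m\|k_x-K_b*k_x\|_{L^1}\le Cm/R$. The Poincaré inequality on a ball then gives
$$|r(x)|\le Cm^{-2}+Ch\,\mathcal M_{A_0h}|\nabla\bar u|(Tx).$$
Integrating against $\mu$ and using Step 1 proves (iii).

*Step 3 (testing).* Conditions (i) and (ii) hold for small $h$. Take $h=n^{-1/(2s)}$. Proposition S.5 provides $T+X\in\mathcal T_n(T)$ with $\|X\|_\infty\le n^{-1/2}$ and
$$\tau(T+X)-\tau(T)\ge c\,m^{-3s-6}h^{s-1}.$$
Under every sequential design, $\mathrm{KL}\le1/(2\sigma^2)$. Since $m\asymp\log^2n$, the result follows from (F4). ∎

### S.8 Proof of Theorem 4.2(b) and (c)

The set $E$ will now have small measure, so we need oscillation near every point of the attractor.

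**Lemma S.6.** *Let $T$ be $C^\infty$, let $0<\varepsilon<1$, and put $R=h^{-\varepsilon}$. For all small $h$ and every Borel set $E$, there is $\varphi$ with $\|\varphi\|_{C^s}\le1$ for which condition (iii) holds with $A_0=3$ and $\gamma=h^{3d\varepsilon}$.*

*Proof. Step 1 (stretching with small distortion).* Fix $x\in\Lambda_T$ and a large integer $r$. On the ball $|z|\le2$, put $g_j(z)=T^j(x+hz)-T^jx$. Then
$$g_{j+1}=DT(T^jx)g_j+\Phi_j(g_j),$$
where the $\Phi_j$ are uniformly smooth and vanish to second order at zero.

By the chain rule, each derivative of $\Phi_j(g)$ of order at most $r$ is a sum of terms bounded by products of at least two factors $\|D^ig\|_\infty$, with $i\ge0$ and total order at most $r$. Interpolating each factor gives
$$\|\Phi_j(g)\|_{C^r}\le C_r\|g\|_\infty\|g\|_{C^r}\quad\text{when }\|g\|_\infty\le1.$$

Choose a small $c_r\le1/C_r$, and let $k$ be the first index with $\|g_k\|_\infty>c_r$. Expansion along the unstable manifold of $x$ gives $k\le C_2\log(1/h)<N$, with $C_2$ independent of $r$. Therefore
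$$\|g_k\|_{C^r}\le(\|DT\|_\infty+1)^k\|g_0\|_{C^r}\le h^{-C_3},$$
with $C_3$ independent of $r$. Also $\|g_k\|_\infty\le Cc_r$.

Take $r>2C_3/\varepsilon$. Interpolation gives $\|Dg_k\|_\infty\le h^{-\varepsilon/2}$ for small $h$. Since $b=h^{1+\varepsilon}$, the map $T^k$ sends every ball of radius $b$ inside $\{|x'-x|\le2h\}$ into a ball of radius $h^{\varepsilon/2}$. It sends $\{|x'-x|\le2h-b\}$ onto a connected set $\Gamma$ of diameter at least $c_r/2$.

*Step 2 (counting).* Cover $\mathbb T^d$ by $O(m^{2d})$ balls of radius $m^{-2}$ centered on a grid. Choose smooth functions $\varphi_i\ge0$ that equal one on the doubled balls, with $\sum_i\varphi_i\le C$ and $\|\varphi_i\|_{C^s}\le Cm^{2s}$. Let $\bar u_i$ be the function $\bar u$ built from $\varphi_i$.

The set $\Gamma$ meets at least $cm^2$ of the balls. For each such $i$, Step 1 gives a point $x_i'$ within $2h$ of $x$ with
$$\bar u_i(x_i')\ge K_b*(\varphi_i\circ T^k)(x_i')=1.$$
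On the other hand, $\sum_i\bar u_i(x)\le Cm$. So one of these indices has $\bar u_i(x)\le1/2$. For that index, $|\nabla\bar u_i|\ge1/(4h)$ at some point within $2h$ of $x$.

Because $\|D^2\bar u_i\|_\infty\le Cm/b^2$, the gradient stays above $1/(8h)$ on a ball of radius $ch/(mR^2)$. Hence, for every $x\in\Lambda_T$,
$$\sum_i\mathcal M_{3h}|\nabla\bar u_i|(x)\ge c\,h^{-1}(mR^2)^{-d}.$$
Integrate over $E$, choose the index with the largest integral, and normalize $\varphi_i$. This loses only powers of $m$, which proves the lemma. ∎

*Proof of (b).* Choose $a$ with $\rho<a<\min\{1,\,2(s-1)/(2s+d)\}$. This is possible because $s>d/2$. Put $q=1/(1-a)$. By the monotonicity noted before (3),
$$\kappa:=a(2s+d-D_q)-(s-1)>0.$$
Let $h\to0$ along dyadic scales for which $\mathcal Z_q(h)=h^{(q-1)D_q+o(1)}$.

Cubes with mass below $2^{-1/(q-1)}h^d$ contribute at most $h^{d(q-1)}/2\le\mathcal Z_q(h)/2$ to the sum in (2). Sort the other cubes into $O\{\log(1/h)\}$ classes by mass. One class consists of $\nu$ cubes with masses in an interval $(p/2,p]$, where
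$$\nu p^q\ge c\,\mathcal Z_q(h)/\log(1/h). \tag{S.7}$$
Let $E$ be their union. Then $\mu(E)\ge ch^d$. By (S.7) and Hölder's inequality,
$$\mu(E)\ge\frac{c\,\nu^a\mathcal Z_q(h)^{1/q}}{\log(1/h)},\qquad\mu(E^{Ah})\le C_A\,\nu^a\mathcal Z_q(h)^{1/q}.$$
So condition (ii) holds.

Set $n(h)=\lfloor1/(\nu h^{2s+d})\rfloor$, which lies between $h^{-2s}/2$ and $h^{-2s-d}$. Then
$$h^{s-1}\mu(E)\ge n(h)^{-a}h^{-\kappa+o(1)},\qquad m^2h^{2s-2}=o\{n(h)^{-a}\}.$$
Apply Lemma S.6 with $\varepsilon$ so small that (i) holds and $(6d+s+1)\varepsilon<\kappa$. Proposition S.5 gives a perturbation $X_h$ with
$$\sup_{\|\varphi\|_{C^s}\le1}\Big|\int\varphi\,d(\mu_{T+X_h}-\mu_T)\Big|\ge n(h)^{-a}. \tag{S.8}$$

For every $n\le n(h)$ we have $\|X_h\|_\infty\le h^s\le n^{-1/(2s)}$ and $n\|X_h\|_{L^2}^2\le Cn\nu h^{2s+d}\le C$. By (F4), for all such $n$ and all $\varphi$,
$$R_n^{\rm rnd}(T,\varphi)\ge c\,\Big|\int\varphi\,d(\mu_{T+X_h}-\mu_T)\Big|. \tag{S.9}$$

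For $a'>a$, the functionals $n(h)^{a'}(\mu_{T+X_h}-\mu_T)$ have unbounded norms on $C^s$, by (S.8). The Banach–Steinhaus theorem shows that they are unbounded at every $\varphi$ in a residual set. Intersecting these sets along sequences $a,a'\downarrow\rho$ and using (S.9) proves (b). ∎

*Proof of (c).* The construction now applies at every small dyadic $h$. Choose $a$, arbitrarily close to $\rho$, so that the concave function $t\mapsto(t-1)D_t$ is differentiable at $q$.

Write $p=h^\beta$ and $\nu=h^{-f}$, where $\beta$ and $f$ are bounded. For every $t>1$ we have $\nu(p/2)^t\le\mathcal Z_t(h)$. Together with (S.7), this shows that each limit point of $(\beta,f)$ satisfies
$$t\beta-f\ge(t-1)D_t\quad\text{for all }t>1,\ \text{ with equality at }t=q.$$
The supporting line at $q$ is unique, so $f$ converges. Hence $\log n(h)/\log(1/h)$ has a positive limit.

For every large $n$ there is therefore a dyadic $h$ with $n\le n(h)\le n^{1+o(1)}$. Now (S.8) and (S.9) give $\sup_\varphi R_n^{\rm rnd}(T,\varphi)\ge n^{-a-o(1)}$. Let $a\downarrow\rho$, and combine this with part (a), whose constant does not depend on $\varphi$. ∎
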